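\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\newtheorem*{lem}{Lemma}
\newtheorem*{prop}{Proposition}
\newtheorem*{thm}{Theorem}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\Dt}{{}^3D_4}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\rec}{rec}
\DeclareMathOperator{\std}{std}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Triality groups as Galois groups over $\Q$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\bf Abstract} Let $\Dt(q)$ be Steinberg's simple triality group. We prove that $\Dt(p)$ is a Galois group over $\Q$ for a set of primes $p$ of positive density. The same holds for $\Dt(p^k)$, for any fixed $k$. For every prime $p$, we also realize $\Dt(p^k)$ for infinitely many $k$. The extensions ramify at two primes at most. They are obtained, through Arthur's classification, from modular forms on the compact group of type $D_4$. The main point is to find an eigenform on which an automorphism of the coefficients acts as triality. Such a form exists because a certain space of forms has dimension prime to $3$.

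\bigskip

{\bf Introduction}

\bigskip

Let $q$ be a power of a prime $p$. The Dynkin diagram of type $D_4$ has a symmetry of order $3$. Twisting the Frobenius of $\F_q$ by this symmetry gives the finite simple group $\Dt(q)$, of order $q^{12}(q^8+q^4+1)(q^6-1)(q^2-1)$. We consider the inverse Galois problem for these groups.

Two methods have produced infinite families of simple groups of Lie type over $\Q$. The first is rigidity. It gives $G_2(p)$ and, under congruence conditions on $p$, several other exceptional groups, cf. \cite{MM} chapter II. These conditions were removed for $E_8(p)$ and $F_4(p)$ in \cite{Y}, \cite{GM}, \cite{GLY}. For the triality groups, the realizations found by rigidity are over abelian number fields. The second method reduces modulo $p$ the Galois representations attached to automorphic forms. Wiese \cite{Wi} and Khare, Larsen and Savin \cite{KLS1}, \cite{KLS2} obtained in this way groups of types $A_1$, $C_n$, $B_n$, $G_2$ over $\F_{p^k}$, for fixed $p$ and infinitely many $k$. Zenteno \cite{Z} treated even orthogonal groups. For types $A_1$ and $C_n$, there are also results for fixed $k$ and a positive density of $p$, cf. \cite{DW}, \cite{ADSW}. As far as we know, neither method had given an infinite family of triality groups over $\Q$. We prove the following two assertions.

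\medskip

(1) For every $k\geq 1$, the group $\Dt(p^k)$ is a Galois group over $\Q$ for all $p$ in a set of primes of positive density. In particular, this holds for $\Dt(p)$.

\medskip

(2) For every prime $p$, the group $\Dt(p^k)$ is a Galois group over $\Q$ for infinitely many $k$.

\medskip

The difficulty is one of rationality. A homomorphism into $\Dt(q)$ is a homomorphism into the adjoint group of type $D_4$ over $\bar\F_p$ on which the $q$-power map acts as triality does. We therefore want a Hecke eigensystem $x$ and an automorphism $\sigma$ of its field of coefficients such that $\sigma(x)=\tau(x)$, where $\tau$ is a triality. Prescribing local components can make the image of the Galois representation large. It does not by itself impose such a relation, because it gives no upper bound for the field of coefficients.

The proof has three steps. The first is a count. Let $G$ be the adjoint group of the special orthogonal group of the lattice $E_8$. It has a triality defined over $\Q$; for the use of this triality on modular forms of level one, see \cite{CL}. We choose an element $s$ of the dual torus, of large prime order $N$, which triality sends to a conjugate of one of its own powers. For a suitable prime $\ell$, this element defines a cuspidal representation of $G(\F_\ell)$, hence a space $M(s)$ of algebraic modular forms in the sense of Gross \cite{Gr}. We find
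$$(3)\qquad \dim M(s)=\frac{(\ell^2-1)^3(\ell^6-1)}{3^5\cdot 5^2\cdot 7}.$$
For $\ell\equiv 4 \bmod 9$, this integer is prime to $3$. If $\sigma\in\Aut(\C)$ acts correctly on the $N$-th roots of unity, then $\tau^{-1}\sigma$ permutes the eigensystems of $M(s)$ and respects their multiplicities. So it has an orbit whose length $m$ is prime to $3$. On this orbit, $\sigma^m$ acts as the triality $\tau^m$.

The second step shows that the Galois representations attached to $M(s)$ have large image. Here we follow the method of the auxiliary prime of \cite{KW}, \cite{Wi}, \cite{KLS1}, and we use the theorem of Larsen and Pink on finite subgroups. This gives (2). The third step fixes one eigensystem and lets $p$ vary. Larsen's maximality theorem then gives (1).

Section 1 contains the group theory and the choice of $\ell$. The count is made in section 2. In section 3 we construct the Galois representations and determine their Zariski closures. The results are stated precisely and proved in section 4.

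The method has limits. It does not reach all primes $p$ in (1), it gives no explicit value for the density, and it gives no regular extension of $\Q(t)$. Also, we use Arthur's classification \cite{A} and its extension to inner forms \cite{Tb} as they are published. Their proofs appeal to the twisted weighted fundamental lemma, and our results inherit this dependence. See \cite{AGIKMS} for an account of it and \cite{HD} for recent work on the weighted fundamental lemma.

\section{Preliminaries}

\subsection{Notation}\label{notation}

Put $\Gamma_\Q=\Gal(\bar\Q/\Q)$. For each prime $v$, we fix a Weil group $W_v\subset\Gamma_\Q$, with inertia group $I_v$, and an arithmetic Frobenius element $\Frob_v$. Ramification always refers to finite primes, and density means Dirichlet density. We write $\mu_N$ for the group of $N$-th roots of unity and $H'^0$ for the identity component of an algebraic group $H'$.

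Let $H$ be the split adjoint group of type $D_4$ over $\Z$ and let $\Omega$ be an algebraically closed field. For $h\in H(\Omega)$, let $P(h)$ be the characteristic polynomial of $\Ad(h)$ on $\Lie(H)$. It is invariant under all automorphisms of $H$. We use the same notation for elements of $Spin_8$.

For a maximal torus $T$ of $H_\Omega$, let $\Sigma\subset X^*(T)$ be the root system, $W$ its Weyl group and $A=\Aut(\Sigma)$. The group $A$ acts on $T$ and on its inverse image in $Spin_8$. It is a Weyl group of type $F_4$, and $A/W\simeq\mathfrak S_3$. Put $\Phi=X^4-X^2+1$. This is the characteristic polynomial of a Coxeter element of $A$. We have

\medskip

(1) if $c\in A$ has characteristic polynomial $\Phi$, then $c$ has order $12$, $c^6=-1$, and the image of $c$ in $A/W$ has order $3$.

\medskip

The first two assertions are clear. An element of $A$ whose image has order $1$ or $2$ is conjugate to a signed permutation matrix. Its characteristic polynomial is then a product of polynomials $X^j\pm1$, so it is not $\Phi$.

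\subsection{Coxeter points}\label{coxeter}

Let $N>3$ be a prime different from the characteristic of $\Omega$. We call $t\in H(\Omega)$ a {\it Coxeter point of order $N$} if it has order $N$ and if there exist a maximal torus $T$ containing $t$, an element $c\in A$ with characteristic polynomial $\Phi$ and $a\in(\Z/N\Z)^\times$ such that
$$c(t)=t^a.$$
Then $\Phi(a)=0$, so $a$ has order $12$. Conversely, given $T$, $c$ and an element $a$ of order $12$, such a point exists: the $N$-torsion of $T$ is an $\F_N$-vector space on which $c$ has characteristic polynomial $\Phi$. The set of Coxeter points of order $N$ is stable under the automorphisms of $H$ and under powers prime to $N$.

We say that $N$ is {\it large} if it exceeds an absolute constant, which we shall increase finitely many times. Let $t$, $T$, $c$ be as above. Then

\medskip

(1) a given non-zero character $\chi$ of the root lattice satisfies $\chi(t)\neq1$ as soon as $N$ exceeds a bound depending only on $\chi$.

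\medskip

Indeed, suppose $\chi(t)=1$. All the $c^j(\chi)$ are then trivial on $t$. Since $\Phi$ is irreducible, they span a sublattice of finite index in $X^*(T)$. The point $t$ defines a character of order $N$ of the quotient. So $N$ divides this index, and there are only finitely many possible $c$.

\begin{lem} Suppose that $N$ is large. Then no root is trivial on $t$, the stabilizer of $t$ in $A$ is trivial, and the centralizer of $t$ in $H$ is $T$. If $u\in A$ sends $t$ to a power of $t$, then $u$ is a power of $c$.
\end{lem}

Proof. For each $u\neq1$ in $A$, choose a character $\chi_u$ not fixed by $u$. Apply (1) to the roots and to the characters $u^{-1}(\chi_u)-\chi_u$. This gives the first two assertions, and they imply the third. The group of those $u$ which preserve $\langle t\rangle$ embeds in $(\Z/N\Z)^\times$, so it commutes with $c$. The space $X^*(T)\otimes\Q$ is a line over the field $\Q[c]\simeq\Q(\mu_{12})$. Hence $u$ is a root of unity of this field, that is, a power of $c$. $\square$

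\medskip

We shall also use the following remark, where $p\neq N$:

\medskip

(2) if $t\in H(\bar\Z_p)$ is a Coxeter point of order $N$, so is its reduction in $H(\bar\F_p)$.

\medskip

Indeed, $t$ is conjugate over $\bar\Q_p$ to a point $t_0$ of the split torus. Reduction is injective and $A$-equivariant on the $N$-torsion of this torus, so the reduction of $t_0$ is a Coxeter point. The reductions of $t$ and $t_0$ are semisimple and have the same trace on every Weyl module. They are therefore conjugate.

\subsection{Groups over $\F_q$}\label{finite}

Take $\Omega=\bar\F_p$. Let $Fr$ be the Frobenius endomorphism of an $\F_q$-structure on $H$. We write $H^{Fr}$ for the group of its fixed points and $(H^{Fr})'$ for the derived group. When $Fr$ acts on the Dynkin diagram with order $3$, these two groups are equal to the simple group $\Dt(q)$. In this case, the rational points of the simply connected cover also map onto $H^{Fr}$.

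\begin{lem} Suppose that $H^{Fr}$ contains a Coxeter point of large order $N$. Then $q^{12}\equiv1\bmod N$. If the order of $q$ modulo $N$ is divisible by $3$, then $H^{Fr}=\Dt(q)$.
\end{lem}

Proof. Let $t$ be this point. Its centralizer $T$ is stable under $Fr$. There is $u\in A$ such that $Fr(t')=u(t')^q$ for all $t'\in T$. The order of the image of $u$ in $A/W$ is the order of $Fr$ on the diagram. Since $u(t)^q=t$, lemma \ref{coxeter} gives $u=c^j$, with $a^jq=1$ in $\Z/N\Z$. So $q^{12}\equiv1$. If $3$ divides the order of $q$, then $3$ does not divide $j$, and we conclude by \ref{notation}(1). $\square$

\medskip

The field $\F_q$ can be bounded by means of the polynomials $P(h)$:

\medskip

(1) suppose that $q=p^f>5$ and that $P(h)$ has coefficients in $\F_{p^e}$ for all $h\in(H^{Fr})'$; then $f$ divides $e$.

\medskip

To see this, let $\theta$ be the highest root for an $Fr$-stable Borel pair and let $z$ generate $\F_q^\times$. The element $h=\check\theta(z)$ lies in the image of the perfect group $SL_2(\F_q)$, hence in $(H^{Fr})'$. The eigenvalues of $\Ad(h)$ are $z^{\pm2}$, $z^{\pm1}$ and $1$, with multiplicities $1$, $8$ and $10$. These five values are distinct. So $z^{p^e}=z^{\pm1}$. If $e'$ is the remainder of $e$ modulo $f$, we get $p^{e'}\equiv\pm1\bmod (q-1)$. Since $p^{e'}+1\leq q/2+1<q-1$, this forces $e'=0$.

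\subsection{A criterion for large subgroups}\label{large}

We use the following theorem of Larsen and Pink, \cite{LP} theorem 0.5. There is a representation ${\cal E}_0$ of $H$ over $\Z$ with the property below. Let $\Delta\subset H(\Omega)$ be a finite subgroup such that every $\Delta$-stable subspace of ${\cal E}_0\otimes\Omega$ is $H$-stable. Then $\Omega$ has positive characteristic, and $(H^{Fr})'\subset\Delta\subset H^{Fr}$ for some Frobenius endomorphism $Fr$.

Put ${\cal E}={\cal E}_0\oplus\Lie(H)$. The stabilizers in $H$ of the subspaces of ${\cal E}\otimes\Omega$, for varying $\Omega$, are the geometric fibres of one morphism of finite type over $\Z$. We fix an integer $J$ which bounds their numbers of connected components.

Let $\Delta$ be a subgroup of $H(\Omega)$ and let $t,g\in\Delta$. Consider the conditions

\medskip

(1) $t$ is a Coxeter point of large order $N$, and $gtg^{-1}=t^b$, where $b$ has order $4$ modulo $N$;

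\medskip

(2) for every closed subgroup $H'\supset\Delta$ with at most $J$ components, the image of $g$ in $H'/H'^0$ has odd order.

\begin{lem} Assume (1) and (2).

(i) If $\Omega=\bar\F_p$ and $\Delta$ is finite, then $(H^{Fr})'\subset\Delta\subset H^{Fr}$ for some $Fr$.

(ii) If $\Omega$ has characteristic $0$, then $\Delta$ is Zariski dense in $H$.
\end{lem}

Proof. Take a $\Delta$-stable subspace of ${\cal E}\otimes\Omega$ and let $H'$ be its reduced stabilizer. We show that $H'=H$. Let $T$ be the centralizer of $t$. By \ref{coxeter}(1), distinct weights of $T$ in ${\cal E}$ take distinct values on $t$. So the subspace is $T$-stable and $T\subset H'^0$.

By (2), an odd power of $g$ lies in $H'^0$. This power normalizes $T$. Its image $u$ in $W$ acts on $\langle t\rangle$ with order $4$. By lemma \ref{coxeter}, we have $u=c^{\pm3}$, hence $u^2=-1$. Now $u$ belongs to the Weyl group of the reductive quotient of $H'^0$, whose roots form a subsystem $\Sigma'$ of $\Sigma$. Since $u$ fixes no non-zero vector, $\Sigma'$ has rank $4$. The only proper subsystems of rank $4$ are of type $4A_1$, and their Weyl groups have no element of order $4$. Therefore $\Sigma'=\Sigma$ and $H'=H$.

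The theorem of Larsen and Pink now gives (i). In characteristic $0$, it shows that $\Delta$ is infinite. The Lie algebra of the Zariski closure of $\Delta$ is then a non-zero $\Delta$-stable subspace of $\Lie(H)$. It is $H$-stable, so it is all of $\Lie(H)$. $\square$

\subsection{The auxiliary prime}\label{auxiliary}

Fix a prime $p_0$. Let $L$ be the compositum of $\Q(\mu_{45})$ and of all Galois extensions of $\Q$ of degree at most $J$ which are unramified outside $p_0$. By Hermite's theorem, $L/\Q$ is finite. Let $N\neq p_0$ be a large prime with $N\equiv 1\bmod 12$. In particular, we assume $N>J$. We say that a prime $\ell>7$, different from $p_0$, is {\it adapted to $(p_0,N)$} if

\medskip

(1) $\ell$ has order $4$ modulo $N$;

(2) $\ell\equiv4\bmod 9$;

(3) $\Frob_\ell$ has odd order in $\Gal(L/\Q)$.

\medskip

Such primes exist. Indeed, $4$ has order $3$ in $(\Z/9\Z)^\times$, so it lifts to an element of $\Gal(L/\Q)$ whose order is a power of $3$. The field $L$ is unramified at $N$, so it is linearly disjoint from $\Q(\mu_N)$. It remains to apply Chebotarev's theorem. Note that (3) implies $\ell\equiv1\bmod5$.

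In sections 2 and 3, we fix $p_0$, $N$, an adapted prime $\ell$ and an element $a\in(\Z/N\Z)^\times$ of order $12$.

\section{Algebraic modular forms}

\subsection{The group $G$}\label{group}

Let $\Lambda$ be the lattice $E_8$. We view it as a maximal order in the definite octonion algebra over $\Q$, with the norm form. Put $G'=SO(\Lambda)$ and let $G$ be its adjoint group. These are reductive groups over $\Z$. They are split over every $\Z_v$ and compact over ${\mathbb R}$. Put $K'_v=G'(\Z_v)$, $K_v=G(\Z_v)$, $K'=\prod_vK'_v$ and $K=\prod_vK_v$. We recall why

\medskip

(1) $G(\A_f)=G(\Q)K$, and $G(\Z)$ has order $2^{12}\cdot3^5\cdot5^2\cdot7$.

\medskip

Over $\Q$ or $\Q_v$, the points of $G$ are the proper similitudes modulo scalars. Those which come from $G'$ are the ones whose multiplier is a square. The multipliers of $K_v$ are the classes of the units. Those of $G(\Q)$ are the classes of the positive rational numbers, as one sees by multiplying by octonions. The inverse image of $K_v$ in $G'(\Q_v)$ is $K'_v$. It follows that every double coset in $G(\Q)\backslash G(\A_f)/K$ meets the image of $G'(\A_f)$, and that $G(\Z)=G'(\Z)/\{\pm1\}$. We have $G'(\A_f)=G'(\Q)K'$, because $\Lambda$ is alone in its genus and has a reflection. Finally, $G'(\Z)$ has index $2$ in the Weyl group of $E_8$, whose order is $2^{14}\cdot3^5\cdot5^2\cdot7$. This proves (1).

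The dual group of $G$ is $Spin_8(\C)$. Let $\hat T$ be its maximal torus. We use for it the notations $W$ and $A$ of \ref{notation}. Fix $c\in A$ with characteristic polynomial $\Phi$ and let $\tau$ be the diagram automorphism in the coset $Wc$. It has order $3$. Then

\medskip

(2) there is an automorphism $\tau_G$ of $G$, defined over $\Q$, which induces $\tau$ and preserves $K$.

\medskip

The principle of triality gives an automorphism over $\Q$ inducing $\tau$, cf. \cite{KMRT} \S35. Since $G$ is adjoint, the hyperspecial subgroups of $G(\Q_v)$ are all conjugate. So the image of $K$ is conjugate to $K$ under $G(\A_f)$, hence under $G(\Q)$ by (1). We correct the automorphism by this conjugation. Over each $\Q_v$, the automorphism $\tau_G$ is then the product of a pinned automorphism and of the conjugation by an element of $K_v$.

\subsection{Cuspidal representations of $G(\F_\ell)$}\label{cuspidal}

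Since $N$ is odd, the $N$-torsion of $\hat T$ is identified with that of its image in $H(\C)$. Let ${\cal S}$ be the finite set of elements of order $N$ of $\hat T$ whose images are Coxeter points. It is stable under $A$ and under $\Aut(\C)$.

Let $s\in{\cal S}$. By \ref{auxiliary}(1), \ref{notation}(1) and lemma \ref{coxeter}, there is a unique $w\in W$ such that $w(s)=s^\ell$, and we have $w^2=-1$. After the usual choice of generators for the multiplicative groups of the extensions of $\F_\ell$, the element $s$ defines a character in general position of a maximal torus of type $w$ of $G_{\F_\ell}$. This torus is anisotropic. Its group of rational points has order $(\ell^2+1)^2$ and is killed by $\ell^2+1$. Let $U(s)$ be the irreducible cuspidal representation of $G(\F_\ell)$ that Deligne and Lusztig attach to this character. We also view it as a representation of $K_\ell$. The dimension and character formulas of \cite{DL} give the following properties.

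\medskip

(1) The class of $U(s)$ depends only on the orbit $Ws$. Its conjugate by $\sigma\in\Aut(\C)$ is $U(\sigma(s))$. Its transform by $\tau_G$ is $U(\tau(s))$.

\medskip

(2) $\dim U(s)=(\ell^2-1)(\ell^4-1)^2(\ell^6-1)/(\ell^2+1)^2=(\ell^2-1)^3(\ell^6-1)$.

\medskip

(3) The character of $U(s)$ vanishes at every semisimple element whose order does not divide $\ell^2+1$.

\medskip

Since $-1\in W$, the representation $U(s)$ is self-dual.

\subsection{The space $M(s)$}\label{space}

Let $\rho=(3,2,1,0)$ be the half-sum of the positive roots of $G$. It belongs to the root lattice. Let $V$ be the irreducible complex representation of $G$ with highest weight $\rho$. By Weyl's formula, its character on a maximal torus is
$$(1)\qquad \rho^{-1}\prod_{\alpha>0}(1+\alpha).$$
In particular, $\dim V=2^{12}$. For $s\in{\cal S}$, let $M(s)$ be the space of functions $f:G(\A_f)\to V\otimes U(s)$ such that
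$$f(\gamma g\kappa)=(\gamma\otimes \kappa_\ell^{-1})f(g)\qquad\text{for all }\gamma\in G(\Q),\ g\in G(\A_f),\ \kappa\in K.$$

\begin{lem} The dimension of $M(s)$ is $(\ell^2-1)^3(\ell^6-1)/(3^5\cdot5^2\cdot7)$. It is prime to $3$.
\end{lem}

Proof. By \ref{group}(1), the map $f\mapsto f(1)$ identifies $M(s)$ with the space of invariants of $G(\Z)$ in $V\otimes U(s)$. We show that every $\gamma\neq1$ in $G(\Z)$ has trace $0$ on this tensor product. Since $\ell>7$, the reduction of $\gamma$ modulo $\ell$ is semisimple and has the same order as $\gamma$. The integer $\ell^2+1$ is not divisible by $3$, $4$ or $7$. It is not divisible by $5$ either, because $\ell\equiv1\bmod5$. So, by \ref{cuspidal}(3), the trace of $\gamma$ on $U(s)$ vanishes unless $\gamma$ has order $2$. If $\gamma$ has order $2$, some root takes the value $-1$ on it, because $G$ is adjoint. Its trace on $V$ then vanishes by (1).

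Thus $\dim M(s)=2^{12}\dim U(s)/|G(\Z)|$, which is the stated number. Since $\ell\equiv4\bmod9$, the $3$-adic valuations of $\ell^2-1$ and $\ell^6-1$ are $1$ and $2$. The numerator therefore has valuation $5$. $\square$

\subsection{Two actions on the eigensystems}\label{actions}

The spherical Hecke algebras at the primes $v\neq\ell$ act on $M(s)$. Since $G({\mathbb R})$ is compact, they act by commuting normal operators. So $M(s)$ is the sum of their common eigenspaces. We describe an eigensystem by the family $x=(x_v)_{v\neq\ell}$ of its Satake parameters $x_v\in\hat T/W$. Let $m(s,x)$ be the dimension of the corresponding eigenspace. We say that $x$ {\it occurs} in $M(s)$ if $m(s,x)\neq0$.

The group $\Aut(\C)$ and the automorphism $\tau$ act on $\hat T/W$, and these actions commute. We have

\medskip

(1) $m(\sigma(s),\sigma(x))=m(s,x)$ for all $\sigma\in\Aut(\C)$;

\medskip

(2) $m(\tau(s),\tau(x))=m(s,x)$.

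\medskip

Indeed, $\rho$ is fixed by every diagram automorphism. So the representation $V$ of $G(\Q)$ is isomorphic to its conjugate by $\sigma$ and to its transform by $\tau_G$. With \ref{cuspidal}(1), this gives a $\sigma$-linear bijection $M(s)\to M(\sigma(s))$ which commutes with the operators defined by the double cosets. The Satake isomorphism is defined over $\Q$, because $\rho$ is a character of a maximal torus of $G$. This proves (1). In the same way, $f\mapsto f\circ\tau_G^{-1}$ gives a linear bijection $M(s)\to M(\tau(s))$. It carries each Hecke operator to its transform by $\tau_G$, whence (2).

Let $x$ occur in $M(s)$. By (1), its orbit under $\Aut(\C)$ is finite, so its Hecke eigenvalues generate a number field. We denote by $F_x$ the subfield generated by the coefficients of the polynomials $P(x_v)$, $v\neq\ell$.

From now on, we fix $s\in{\cal S}$ such that $c(s)=s^a$.

\begin{prop} Let $\sigma\in\Aut(\C)$ act on $\mu_N$ by $\zeta\mapsto\zeta^a$. There exist an eigensystem $x$ occurring in $M(s)$ and an integer $m\geq1$ prime to $3$ such that $\sigma^m(x)=\tau^m(x)$. In particular, $\sigma^m$ is the identity on $F_x$.
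\end{prop}

Proof. We have $\sigma(s)=s^a=c(s)\in W\tau(s)$. By (1), (2) and \ref{cuspidal}(1), the map $\tau^{-1}\sigma$ permutes the eigensystems which occur in $M(s)$, and $m(s,x)$ is constant on each orbit. If all the orbits had length divisible by $3$, then $3$ would divide $\dim M(s)$, contrary to lemma \ref{space}. Take $x$ in an orbit of length $m$ prime to $3$. Since $\sigma$ and $\tau$ commute, we get $\sigma^m(x)=\tau^m(x)$. The last assertion follows from $P(\tau(x_v))=P(x_v)$. $\square$

\section{Galois representations}

\subsection{The results that we use}\label{known}

Let $\rec$ be the local Langlands correspondence for $GL_n$. Arthur attaches to every irreducible representation $\pi_v$ of the split group $G'(\Q_v)$ a parameter $\varphi_{\pi_v}:W_v\times SL_2(\C)\to SO_8(\C)$, defined up to conjugation by $O_8(\C)$, cf. \cite{A} theorem 1.5.1. For a spherical representation, this is the unramified parameter given by the Satake isomorphism.

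The first global result is part of the multiplicity formula for $G'$, proved by Ta\"{\i}bi \cite{Tb} on the basis of \cite{A}.

\medskip

(1) Let $\pi$ be an irreducible automorphic representation of $G'(\A)$. There exist self-dual cuspidal representations $\Pi_i$ of $GL_{n_i}(\A)$ and integers $d_i\geq1$, with $\sum n_id_i=8$, which have the following properties. The eight eigenvalues of the infinitesimal character of $\pi_\infty$ are obtained from those of the $\Pi_{i,\infty}$ by adding $\frac{d_i-1}{2},\frac{d_i-3}{2},\dots,\frac{1-d_i}{2}$. If all the $d_i$ equal $1$, and if the $\Pi_{i,v}$ are tempered at a prime $v$, then $\varphi_{\pi_v}\simeq\bigoplus_i\rec(\Pi_{i,v})$.

\medskip

The second is due to many authors. We take it from \cite{BLGGT} theorem 2.1.1, where the temperedness is expressed as purity.

\medskip

(2) Let $\Pi$ be a self-dual cuspidal representation of $GL_n(\A)$ whose infinitesimal character consists of $n$ distinct integers. Then $\Pi_v$ is tempered for every prime $v$. For every prime $p$ and every isomorphism $\iota:\C\to\bar\Q_p$, there is a continuous representation $\Gamma_\Q\to GL_n(\bar\Q_p)$ whose Frobenius-semisimple Weil--Deligne representation at each $v\neq p$ is $\iota\rec(\Pi_v)$.

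\subsection{The parameter at $\ell$}\label{parameter}

Let $\std:Spin_8\to SO_8$ be dual to $G'\to G$. By \ref{coxeter}(1), the eight eigenvalues of $\std(s)$ are distinct. Their set is stable under $z\mapsto z^\ell$, and $\ell^2\equiv-1\bmod N$. So they form two orbits $\{z_j,z_j^\ell,z_j^{-1},z_j^{-\ell}\}$, for $j=1,2$.

The pull-back $U'$ of $U(s)$ to $G'(\F_\ell)$ is the Deligne--Lusztig representation attached to $\std(s)$. It is again irreducible and cuspidal. Let $\pi_\ell^0$ be its compact induction from $K'_\ell$ to $G'(\Q_\ell)$. This is an irreducible supercuspidal representation of depth zero, cf. \cite{MP} proposition 6.6. It is the only irreducible representation which contains $U'$.

Lust and Stevens \cite{LS} have computed the parameters of such representations, using the description by reducibility points due to M{\oe}glin \cite{Moe}. In our case, where the eigenvalues are simple and different from $\pm1$, their result reads as follows. The parameter $\varphi$ of $\pi^0_\ell$ is $\rec(\rho_1)\oplus\rec(\rho_2)$. Here $\rho_j$ is a self-dual supercuspidal representation of depth zero of $GL_4(\Q_\ell)$, and it contains the cuspidal representation of $GL_4(\F_\ell)$ attached to the orbit of $z_j$. Consequently

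\medskip

(1) $\varphi$ is trivial on $SL_2(\C)$ and is the sum of two inequivalent irreducible orthogonal representations of $W_\ell$; the group $\varphi(I_\ell)$ is generated by an element of order $N$ which has the same eigenvalues as $\std(s)$.

\subsection{Construction}\label{construction}

The infinitesimal character of $V$ is $(6,4,2,0)$. In the standard representation it has the eigenvalue $0$ twice, so \ref{known}(2) does not apply directly. This happens for every weight fixed by triality. We get around it by Taylor's method of congruences \cite{Ty}.

\begin{prop} Let $x$ occur in $M(s)$, let $p\neq\ell$ be a prime and let $\iota:\C\to\bar\Q_p$ be an isomorphism. There is a continuous homomorphism $R=R_{x,\iota}:\Gamma_\Q\to H(\bar\Q_p)$ such that

(i) for $v\neq p,\ell$, $R$ is unramified at $v$ and $P(R(\Frob_v))=\iota P(x_v)$;

(ii) $R(I_\ell)$ is generated by a Coxeter point of order $N$.
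\end{prop}

Proof. We omit $\iota$ from the notation. Let $\Gamma$ be the largest quotient of $\Gamma_\Q$ which is unramified outside $\{p,\ell\}$. Let $V_1$ be the representation of $G'$ with highest weight $(5,4,3,2)$. It is self-dual, with infinitesimal character $(8,6,4,2)$.

Consider an automorphic representation $\pi$ of $G'(\A)$ such that $\pi_\infty\simeq V_1$, $\pi_\ell\simeq\pi_\ell^0$, and $\pi_v$ is $K'_v$-spherical for $v\neq p,\ell$. The numbers $\pm8,\pm6,\pm4,\pm2$ are distinct integers and no two of them differ by $1$. So all the $d_i$ in \ref{known}(1) equal $1$, and \ref{known}(2) applies to every $\Pi_i$. Taking a direct sum, we obtain

\medskip

(1) a continuous representation $r_\pi:\Gamma\to GL_8(\bar\Q_p)$ such that $\tr r_\pi=\tr\varphi_{\pi_v}$ on $W_v$ for all $v\neq p$.

\medskip

Let $f\in M(s)$ be a non-zero eigenform for $x$. Its pull-back $f'$ to $G'(\A_f)$ is non-zero, since $f(1)\neq0$. For a cocharacter $\nu$ of $G'_{\Q_v}$, the natural map $K'_v\nu(v)K'_v/K'_v\to K_v\nu(v)K_v/K_v$ is bijective. So $f'$ is an eigenform, and its Satake parameters are the $\std(x_v)$.

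Let ${\cal O}$ be the ring of integers of a finite extension of $\Q_p$ over which $U'$, the eigenvalues of $f'$ and $\tr\varphi$ are defined. Let ${\bf T}$ be the tensor product of the spherical Hecke algebras of $G'$ at the primes $v\neq p,\ell$, with coefficients in ${\cal O}$. Fix a stable ${\cal O}$-lattice $U'_{\cal O}$ in $U'$. For $n\geq2$, let $K'(n)$ be the group of the $\kappa\in K'$ such that $\kappa_p\equiv1\bmod p^n$. For an ${\cal O}[K'_p]$-module $B$, let $S_n(B)$ be the module of functions
$$\phi:G'(\Q)\backslash G'(\A_f)\to B\otimes U'_{\cal O}$$
such that $\phi(g\kappa)=(\kappa_p^{-1}\otimes\kappa_\ell^{-1})\phi(g)$ for $\kappa\in K'(n)$. The component at $p$ of $K'(n)$ has no torsion, so $K'(n)$ acts freely on $G'(\Q)\backslash G'(\A_f)$. Hence $S_n$ is exact.

Let $B_0$ and $B_1$ be the Weyl modules over ${\cal O}$ corresponding to $V$ and $V_1$. After extension of scalars, $S_n(B_0)$ and $S_n(B_1)$ become the spaces of forms of level $K'(n)$, of type $U'$ at $\ell$, and of weights $V$ and $V_1$. The group $K'(n)$ acts trivially on $B_i/p^nB_i$. So there are isomorphisms of ${\bf T}$-modules
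$$(2)\qquad S_n(B_i)/p^nS_n(B_i)\simeq S_n({\cal O}/p^n{\cal O})^{\oplus\,{\rm rank}\,B_i},\qquad i=0,1.$$
The module $S_n(B_0)$ contains a primitive eigenvector for the character $\xi:{\bf T}\to{\cal O}$ defined by $f'$. Let ${\bf T}_n$ be the image of ${\bf T}$ in the endomorphisms of $S_n(B_1)$. By (2), an element of ${\bf T}$ which kills $S_n(B_1)$ also kills $S_n(B_0)/p^nS_n(B_0)$. Therefore $\xi$ induces a homomorphism $\xi_n:{\bf T}_n\to{\cal O}/p^n{\cal O}$.

The algebra ${\bf T}_n$ is a compact subring of a finite product of copies of $\bar\Q_p$. The factors correspond to representations $\pi$ as in (1). Consider the pseudocharacter $\theta_n=(\tr r_\pi)_\pi$ of dimension $8$. For $v\neq p,\ell$ and $j\geq1$, its value at $\Frob_v^j$ is the image of the Hecke operator whose Satake transform is $y\mapsto\tr(y^j)$. This operator has coefficients in $\Z[1/v]$. By Chebotarev's theorem, $\theta_n$ takes its values in ${\bf T}_n$, and the pseudocharacters $\xi_n\circ\theta_n$ are compatible as $n$ varies. By \cite{Ty} theorem 1, their limit is the trace of a continuous semisimple representation $r:\Gamma\to GL_8(\bar\Q_p)$. By construction,

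\medskip

(3) $r(\Frob_v)$ and $\std(x_v)$ have the same characteristic polynomial for $v\neq p,\ell$, and $\tr r=\tr\varphi$ on $W_\ell$.

\medskip

The monodromy operator of $r$ at $\ell$ is nilpotent. By (3) and \ref{parameter}(1), it commutes with an element having eight distinct eigenvalues, so it is zero. Thus $r$ and $\varphi$ are isomorphic on $I_\ell$. The eigenlines of $I_\ell$ form two orbits under $W_\ell$, and each orbit spans an irreducible subspace. So $r$ is semisimple on $W_\ell$, hence isomorphic to $\varphi$ on this group.

By (3), $r$ is self-dual and has trivial determinant. It preserves a non-degenerate bilinear form. This form is symmetric, because \ref{parameter}(1) shows that every $W_\ell$-invariant bilinear form is symmetric. So $r$ takes its values in $SO_8(\bar\Q_p)$. Let $R$ be its composite with $SO_8\to H$. We have $\Ad\circ R=\wedge^2r$, and (i) follows from (3). Two semisimple elements of $SO_8$ with the same eigenvalues are conjugate under $O_8$. So a generator of $R(I_\ell)$ is the transform of the image of $s$ by an automorphism of $H$. This gives (ii). $\square$

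\subsection{The image}\label{image}

Keep the notation of \ref{construction}. After conjugation, $R$ takes its values in $H(\bar\Z_p)$, cf. \cite{BHKT} theorem 4.8. Let $\bar R:\Gamma_\Q\to H(\bar\F_p)$ be the reduction of such a conjugate.

\begin{lem} (i) If $p=p_0$, then $(H^{Fr})'\subset\bar R(\Gamma_\Q)\subset H^{Fr}$ for some $Fr$.

(ii) For every $p\neq\ell$, the image of $R$ is Zariski dense in $H$.
\end{lem}

Proof. Let $t$ generate $R(I_\ell)$ and put $g=R(\Frob_\ell)$. We have $gtg^{-1}=t^\ell$, so \ref{large}(1) holds for $\Delta=R(\Gamma_\Q)$.

Suppose first that $p=p_0$. Let $H'\supset\Delta$ be a closed subgroup with at most $J$ components. The homomorphism $\Gamma_\Q\to H'/H'^0$ is continuous. It is trivial on $I_\ell$, because $N>J$. So it is unramified outside $p_0$ and factors through $\Gal(L/\Q)$. By \ref{auxiliary}(3), the image of $g$ has odd order. Thus \ref{large}(2) holds. The same argument applies to $\bar R$, in view of \ref{coxeter}(2). Lemma \ref{large} gives (i), and also (ii) for $p=p_0$. Denote by $R_0$ one of the homomorphisms attached to $x$ at the prime $p_0$.

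Now let $p$ be arbitrary and let $H'$ be the Zariski closure of $\Delta$. It is enough to show that $H'$ is connected, for then \ref{large}(2) is trivially satisfied. We use an argument of Serre \cite{Se}. The polynomials $P(h)$, $h\in H$, form an irreducible variety $Z$ of dimension $4$, defined over $\Q$. The map $P:T\to Z$ is finite and surjective for a maximal torus $T$.

Let $C'$ be a component of $H'$ and put $C=R^{-1}(C')$. This is a coset of an open subgroup of $\Gamma_\Q$. Since $H$ is connected, $R_0(C)$ is Zariski dense in $H$. By Chebotarev's theorem, the polynomials $P(x_v)$, for the primes $v\neq p,p_0,\ell$ which have a Frobenius element in $C$, are therefore Zariski dense in $Z$. So $P(C')$ is dense in $Z$, and it contains a non-empty open subset of $Z$.

The sets $P(\ker\chi)$, for $\chi\neq0$ in $X^*(T)$, are countably many subvarieties of dimension $3$. As $\bar\Q_p$ is uncountable, there is $h\in C'$ such that $P(h)$ lies in none of them. The semisimple part of $h$ then generates a Zariski dense subgroup of a maximal torus. So $h$ is semisimple, and this torus is contained in $H'^0$. Hence $h\in H'^0$ and $C'=H'^0$. $\square$

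\section{Realization of the triality groups}

\subsection{The results}\label{results}

\begin{thm} (A) There is an integer $k_0$ with the following property. For every prime $p$ and every $k\geq k_0$, there exist an integer $m$ prime to $3$, a prime $\ell$, and a Galois extension of $\Q$ with group $\Dt(p^{km})$ which is unramified outside $\{p,\ell\}$.

(B) For every $k\geq1$, there exist a prime $\ell$ and a set of primes of positive density such that, for each $p$ in this set, $\Dt(p^k)$ is the group of a Galois extension of $\Q$ unramified outside $\{p,\ell\}$.
\end{thm}

We prove (A) in \ref{fixedp} and (B) in \ref{fixedk}.

\subsection{Fixed characteristic}\label{fixedp}

By Zsigmondy's theorem, there is a prime $N$ modulo which $p$ has order $12k$. We have $N\equiv1\bmod 12k$. So $N$ is large if $k_0$ is chosen large enough; we also take $k_0\geq3$. Put $p_0=p$ and $a=p^k$, and choose $\ell$ adapted to $(p,N)$.

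Fix an isomorphism $\iota:\C\to\bar\Q_p$. Let $\sigma_0\in\Aut(\C)$ correspond under $\iota$ to a Frobenius element of $\Gal(\bar\Q_p/\Q_p)$. Apply proposition \ref{actions} to $\sigma=\sigma_0^k$. We obtain an eigensystem $x$ and an integer $m$ prime to $3$ such that $\sigma_0^{km}$ is the identity on $F_x$.

Let $\Delta$ be the image of $\bar R_{x,\iota}$. By proposition \ref{construction}(i) and Chebotarev's theorem, $P(h)$ has coefficients in $\F_{p^{km}}$ for every $h\in\Delta$. By lemma \ref{image}(i), we have $(H^{Fr})'\subset\Delta\subset H^{Fr}$, where $Fr$ defines a structure over some field $\F_q$, $q=p^f$. The group $\Delta$ contains a Coxeter point of order $N$. Lemma \ref{finite} gives $q^{12}\equiv1\bmod N$, so $k$ divides $f$. In particular $q>5$. By \ref{finite}(1), $f$ divides $km$. Therefore $f=km'$, with $m'$ prime to $3$.

The order of $q\equiv a^{m'}$ modulo $N$ is then divisible by $3$. By lemma \ref{finite} again, $H^{Fr}=\Dt(q)$. This group is simple, so $\Delta=\Dt(p^{km'})$. This proves (A).

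\subsection{Fields of definition}\label{fields}

Return to arbitrary data $p_0$, $N$, $\ell$, $a$ as in \ref{auxiliary}, and let $x$ occur in $M(s)$. Let $\lambda$ be a place of $F_x$ above a prime $p\neq\ell$. Denote by $F_\lambda$ the completion and by ${\cal O}_\lambda$ its ring of integers. Choose $\iota$ inducing $\lambda$ and put $R_\lambda=R_{x,\iota}$.

By Chebotarev's theorem, $P(R_\lambda(\gamma))$ has coefficients in $F_\lambda$ for all $\gamma\in\Gamma_\Q$. A theorem of Vinberg \cite{V} says that a Zariski dense subgroup of an adjoint semisimple group, whose adjoint traces lie in a field of characteristic $0$, consists of rational points of a form of the group over this field. So there is a form $H_\lambda$ of $H$ over $F_\lambda$ such that $R_\lambda(\Gamma_\Q)\subset H_\lambda(F_\lambda)$. Let us show that

\medskip

(1) if $\sigma\in\Aut(\C)$ is the identity on $F_x$, then $\sigma^{24}$ is the identity on $\mu_N$.

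\medskip

Choose a prime $p\neq\ell,N$ and a place above it, unramified in a Galois closure of $F_x(\mu_N)$, at which $\sigma$ is the Frobenius. For the induced place $\lambda$, we have $F_\lambda=\Q_p$. Let $t$ generate $R_\lambda(I_\ell)$. The polynomial $P(t)$ has coefficients in $\Q_p$. So the multiset of the $24$ values $\alpha(t)$, $\alpha\in\Sigma$, is stable under $z\mapsto z^p$. These values are primitive $N$-th roots of unity, by lemma \ref{coxeter}. Hence the order of $p$ modulo $N$ divides $24$, which proves (1).

\begin{lem} For all $p$ in a set of density $1$ and all $\lambda$ above $p$, the group $H_\lambda$ has a reductive model ${\cal H}$ over ${\cal O}_\lambda$ with the following property. The group $R_\lambda(\Gamma_\Q)$ is contained in ${\cal H}({\cal O}_\lambda)$ and contains the image of ${\cal H}_{SC}({\cal O}_\lambda)$, where ${\cal H}_{SC}$ is the simply connected cover.
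\end{lem}

Proof. Let $\Gamma_\Q$ act on the $\Q_p$-vector space $\bigoplus_{\lambda|p}\Lie(H_\lambda)$. This representation is semisimple and unramified outside $\{p,\ell\}$. The characteristic polynomial of $\Frob_v$ is the norm of $P(x_v)$ from $F_x$ to $\Q$. As $p$ varies, we thus have a compatible system with rational coefficients. Let $\Delta_p$ be its image and let ${\cal G}_p$ be the Zariski closure of $\Delta_p$ in $\prod_{\lambda|p}{\rm Res}_{F_\lambda/\Q_p}H_\lambda$.

Over $\bar\Q_p$, this product becomes a product of copies of $H$. By lemma \ref{image}(ii), ${\cal G}_p$ maps onto each of them. By Goursat's lemma, it is a product of diagonals, twisted by automorphisms of $H$. In particular, ${\cal G}_p$ is connected, semisimple and adjoint. The field $F_x$ is generated by the coefficients of finitely many $P(x_v)$; we discard the primes $p$ equal to one of these $v$. Two copies of $H$ which come from distinct embeddings of $F_\lambda$ then lie in distinct diagonals, since $P$ is invariant under automorphisms. So ${\rm Res}_{F_\lambda/\Q_p}H_\lambda$ is a quotient of ${\cal G}_p$, hence a direct factor.

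We now use Larsen's theorem, \cite{La} theorem 3.17. For a semisimple compatible system with rational coefficients and with connected adjoint monodromy groups ${\cal G}_p$, it states the following: for $p$ in a set of density $1$, the inverse image of $\Delta_p$ in ${\cal G}_{p,SC}(\Q_p)$ is a hyperspecial maximal compact subgroup. Take such a $p$ and project to the factor attached to $\lambda$. We obtain a reductive model ${\cal H}$ such that $R_\lambda(\Gamma_\Q)$ contains the image of ${\cal H}_{SC}({\cal O}_\lambda)$. This image fixes exactly one point of the building of $H_\lambda$. The compact group $R_\lambda(\Gamma_\Q)$ has a fixed point, so it fixes this one. It is therefore contained in ${\cal H}({\cal O}_\lambda)$. $\square$

\subsection{Fixed exponent}\label{fixedk}

Let $k\geq1$. Take $p_0=2$ and a large prime $N\equiv1\bmod 24k$. Choose $b\in(\Z/N\Z)^\times$ of order $24k$, put $a=b^{2k}$, and choose $\ell$ adapted to $(p_0,N)$. Let $\sigma_0\in\Aut(\C)$ act on $\mu_N$ by $\zeta\mapsto\zeta^b$. Proposition \ref{actions}, applied to $\sigma_0^{2k}$, gives an eigensystem $x$ and an integer $m$ prime to $3$ such that $\sigma_0^{2km}$ is the identity on $F_x$.

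To obtain the residual degree $k$ exactly, we replace $\sigma_0$ by a power, as in \cite{DW}. Let $n$ be the least positive integer such that $\sigma_0^n$ is the identity on $F_x$. It divides $2km$. By \ref{fields}(1), we have $b^{24n}=1$, so $k$ divides $n$. Thus $n=km'$, with $m'$ prime to $3$. Put $\sigma_1=\sigma_0^{m'}$. Then

\medskip

(1) $k$ is the least positive integer such that $\sigma_1^k$ is the identity on $F_x$, and the order of $\sigma_1^k$ on $\mu_N$ is divisible by $3$.

\medskip

Let $E$ be the Galois closure of $F_x(\mu_N)$ over $\Q$. Consider the primes $p\neq\ell,N$ which are unramified in $E$, whose Frobenius class contains the restriction of $\sigma_1$, and which belong to the set given by lemma \ref{fields}. They form a set of positive density. For such a $p$, choose a place of $E$ at which $\sigma_1$ is the Frobenius and let $\lambda$ be its restriction to $F_x$. By (1), the residue field of $F_\lambda$ has $q=p^k$ elements, and the order of $q$ modulo $N$ is divisible by $3$.

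Let ${\cal H}$ be the model given by lemma \ref{fields}. The reduction of $R_\lambda$ is a homomorphism $\Gamma_\Q\to{\cal H}(\F_q)$, unramified outside $\{p,\ell\}$. By proposition \ref{construction}(ii) and \ref{coxeter}(2), its image contains a Coxeter point of order $N$. Lemma \ref{finite} shows that ${\cal H}(\F_q)=\Dt(q)$. The maps
$${\cal H}_{SC}({\cal O}_\lambda)\to{\cal H}_{SC}(\F_q)\to{\cal H}(\F_q)$$
are then both surjective. So the reduction of $R_\lambda$ maps $\Gamma_\Q$ onto $\Dt(p^k)$. This proves (B). $\square$

\end{document}
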